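\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\wt}{\widetilde}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
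\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[2]{\medskip\noindent$\bullet$ {\bf Step #1:} #2.\ }

\begin{document}

\title[KdV limit of FPUT chains in thermal equilibrium]
{The KdV limit of Fermi--Pasta--Ulam--Tsingou chains in thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Fermi--Pasta--Ulam--Tsingou chains with a general asymmetric potential,
started from the Gibbs measure at temperature $T$.
We prove that, as $T\to0$, on the length scale $T^{-1/3}$ and the time scale $T^{-1}$,
the two sound waves converge to solutions of the Korteweg--de Vries equation (KdV)
with independent white noise data.
There is no upper restriction on the number of particles,
so the result holds in the thermodynamic limit.
The limit is identified by a uniqueness theorem for KdV with white noise,
valid on the circle and on the line.
\end{abstract}

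\maketitle

\section{Introduction}

\subsection{Fermi--Pasta--Ulam--Tsingou chains}

We study the Fermi--Pasta--Ulam--Tsingou chain (FPUT) with $N\ge2$ particles:
\begin{equation}\label{FPU}
\begin{cases}
\partial_\tau r_j=p_{j+1}-p_j\\
\partial_\tau p_j=V'(r_j)-V'(r_{j-1}),
\end{cases}
\qquad(\tau,j)\in\R\times\Z/N\Z .
\end{equation}
The stretches $r_j$ and the momenta $p_j$ are viewed as $N$-periodic sequences on $\Z$.
We assume that $V\in C^4(\R)$ and that, for some $c,C>0$,
\begin{equation}\label{V}
\begin{gathered}
V(0)=V'(0)=0,\qquad V''(0)=V'''(0)=1,\\
V(r)\ge c\min(r^2,|r|),\qquad |V'(r)|\le Ce^{CV(r)}.
\end{gathered}
\end{equation}
The values of $V''(0)$ and $V'''(0)$ are a normalization, which can be reached by rescaling
whenever $V''(0)>0$ and $V'''(0)\ne0$.
Examples are the quartic potentials $\frac12r^2+\frac16r^3+\frac\beta{24}r^4$ with $\beta>\frac13$
and the Toda potential $e^r-1-r$.

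Since the work of Zabusky and Kruskal \cite{ZK}, the standard continuum model for \eqref{FPU}
has been the Korteweg--de Vries equation (KdV):
\begin{equation}\label{KdV}
\dt q=-\dx^3q+6q\,\dx q .
\end{equation}
This approximation is a theorem for small, slowly varying data.
See Schneider--Wayne \cite{SW} and Bambusi--Ponno \cite{BP}, and
Hong--Kwak--Yang \cite{HKY} and Kwak--Yang \cite{KY} for profiles of low positive regularity.
Such data have nearly all their energy in the long waves and are far from equilibrium.
The purpose of this paper is to derive \eqref{KdV} for the chain in thermal equilibrium,
where all the modes share the energy equally.

\subsection{Gibbs measures and sound waves}

The flow of \eqref{FPU} is global and preserves the Gibbs measure
\begin{equation}\label{Gibbs}
dP_{N,T}=Z^{-1}\prod_{j=1}^N e^{-\frac1T(\frac12p_j^2+V(r_j))}\,dp_j\,dr_j .
\end{equation}
We take the initial data distributed according to $P_{N,T}$. Given $\eps>0$, set
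\begin{equation}\label{scale}
T=\tfrac12\eps^3,\qquad \tau=24\,\eps^{-3}t .
\end{equation}
The right-moving sound wave, seen from a frame that travels with it, is the distribution on $\R$ given by
\begin{equation}\label{qeps}
q^\eps(t)=\frac1\eps\sum_{j\in\Z}
\Big(p_j(\tau)\,\dl_{\eps(j-\tau)}-r_j(\tau)\,\dl_{\eps(j+\frac12-\tau)}\Big).
\end{equation}
The reflection $(p_j,r_j)\mapsto(-p_{-j},r_{-j-1})$ preserves \eqref{FPU} and \eqref{Gibbs}.
Applying \eqref{qeps} to the reflected chain gives the left-moving wave, which we denote by $\hat q^\eps$.
Both are random elements of the Polish space
\[
\X=C(\R;H^{-1}_\loc(\R)).
\]

Let $\mu_\infty$ be the law of white noise on $\R$.
For $0<L<\infty$, let $\mu_L$ be the law of the periodic extension of white noise on $[0,L)$.
We write $[q]$ for the mean of $q$ over a period, with the convention $[q]=0$ when $L=\infty$.
Suppose that $\eps\to0$ and $N\eps\to L\in(0,\infty]$.
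By the central limit theorem, $(q^\eps(0),\hat q^\eps(0))$ converges in law to $\mu_L\otimes\mu_L$.
The problem is to determine the joint law at different times.

The scaling \eqref{scale} is the one at which dispersion and nonlinearity are of the same order.
On nearly this time scale, Grava--Maspero--Mazzuca--Ponno \cite{GMMP} proved that
the Toda integrals are adiabatic invariants of FPUT, uniformly in $N$.
For fixed $T$ and large times, nonlinear fluctuating hydrodynamics \cite{Spohn}
predicts that the sound waves obey stochastic Burgers equations.
Limits of that kind have been proved for weakly anharmonic models to which a conservative noise is added;
see for example \cite{GH}.
To our knowledge, it has remained open to derive a nonlinear equation
for the equilibrium sound waves of the deterministic chain \eqref{FPU}.

\subsection{Dynamical problem: KdV with white noise}

Kappeler and Topalov \cite{KT} showed that, for $-1\le s\le0$, the solution map of periodic KdV
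extends from smooth real data to a continuous map from $H^s$ to $C(\R;H^s)$.
See also Killip--Vi\c{s}an \cite{KV}.
Quastel and Valk\'o \cite{QV} proved that this flow preserves mean-zero white noise of any variance.
See also Oh \cite{Oh}.
On the line, a flow preserving white noise was constructed by Killip--Murphy--Vi\c{s}an \cite{KMV}.

White noise has no square, even after Wick ordering.
Hence we need a formulation of \eqref{KdV} that can be checked for a limit of chains.
Let $q=B'$ with $B\in L^3_\loc(\R)$ real-valued, and let $z\in\C\setminus\R$.
We call $m_+$ (respectively, $m_-$) a right (respectively, left) \emph{Weyl function} of $q$ at $z$
if $m_\pm-B$ is locally absolutely continuous and
\begin{equation}\label{Ric}
m_\pm'+m_\pm^2=q-z,\qquad \pm\frac{\Im m_\pm}{\Im z}\ge0\qquad\text{on }\R .
\end{equation}
The first relation is Miura's transformation \cite{Miura}. It links \eqref{KdV} to the modified KdV equation
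\begin{equation}\label{mKdV}
\dt m=\dx J(m),\qquad J(m)=-\dx^2m+2m^3+6zm .
\end{equation}
Indeed, if $m$ is smooth and $q=\dx m+m^2+z$, then
\begin{equation}\label{Miura}
(\dx+2m)\big(\dt m-\dx J(m)\big)=\dt q+\dx^3q-6q\,\dx q .
\end{equation}
When $q$ is white noise, $m_\pm$ are continuous, and so $J(m_\pm)$ is a well-defined distribution.

\begin{definition}\label{DEF}
Let $L\in(0,\infty]$. A \emph{Weyl solution} is a random distribution $q=\dx B$,
with $B\in C(\R;L^3_\loc)$ real-valued, having the following properties.
\begin{itemize}
\item[(i)] For every $t\in\R$, the law of $q(t)$ is $\mu_L$.
\item[(ii)] There are random functions $m_\pm(t,x;z)$, with $m_\pm-B$ continuous on
$\R^2\times(\C\setminus\R)$, which almost surely satisfy \eqref{Ric} for all $(t,z)$
and solve \eqref{mKdV} in $\mathcal D'(\R^2)$ for all $z$.
\end{itemize}
\end{definition}

Our first result says that this notion determines a flow.

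\begin{theorem}\label{THM:1}
Let $L\in(0,\infty]$.
\begin{itemize}
\item[\textup{(i)}] Weyl solutions exist. There is a Borel map $\Phi^L:H^{-1}_\loc(\R)\to\X$ such that
every Weyl solution satisfies $q=\Phi^L(q(0))$ almost surely.
\item[\textup{(ii)}] If $L<\infty$, then $\Phi^L$ agrees $\mu_L$-almost everywhere
with the solution map of \cite{KT}.
\item[\textup{(iii)}] As $L\to\infty$, the law of $\Phi^L$ under $\mu_L$ converges weakly
to the law of $\Phi^\infty$ under $\mu_\infty$.
\end{itemize}
\end{theorem}

To prove uniqueness, we associate an entire function of $z$ with each pair of solutions
and show that it vanishes by the Phragm\'en--Lindel\"of principle.
This is modelled on Bennewitz's proof \cite{Ben} of the Borg--Marchenko theorem.
Accurate estimates are needed only along non-real rays.
In particular, it does not matter that the spectrum of $-\dx^2+q$ is all of $\R$ when $L=\infty$.

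\begin{remark}
The idea of defining rough solutions of KdV through a spectral quantity comes from \cite{KV,KMV},
which use the diagonal Green's function at real energies.
We expect that $\Phi^\infty$ is the flow of \cite{KMV}, but we neither prove nor use this.
Parts (ii) and (iii) describe its law without reference to Definition \ref{DEF},
as the infinite-volume limit of periodic KdV.
\end{remark}

\subsection{KdV as a scaling limit}

We can now state the main result.

\begin{theorem}\label{THM:2}
Assume \eqref{V}. Let $\eps\to0$ and $N\eps\to L\in(0,\infty]$.
Then $(q^\eps,\hat q^\eps)$ converges in law in $\X\times\X$ to $(q,\hat q)$, where
\begin{equation}\label{limit}
q(t,x)=\Phi^L(q_0)\big(t,x+6t[\hat q_0]\big),\qquad
\hat q(t,x)=\Phi^L(\hat q_0)\big(t,x+6t[q_0]\big),
\end{equation}
and $q_0,\hat q_0$ are independent with law $\mu_L$.
In particular, for $L=\infty$ the two sound waves converge to
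independent solutions of KdV on the line with white noise data.
\end{theorem}

Thus the limit depends on the potential only through $V''(0)$ and $V'''(0)$.
The translations in \eqref{limit} appear because, on a finite ring,
the speed of sound depends on the total length, which is random under \eqref{Gibbs}.

Our result is in the spirit of the work of Oh and Thomann \cite{OT} on Gibbs dynamics and weak universality
for the two-dimensional wave equation, and some of our estimates resemble theirs.
Following McKean, Bourgain \cite{BO96} and Da Prato--Debussche \cite{DPD},
they write the unknown as an explicit random term plus a smoother remainder.
Every singular product is then an explicit Wick product.
The tail of the Taylor expansion of the nonlinearity carries a positive power of $\eps$,
and it is removed by a crude bound.

Their method cannot be applied to $q^\eps$, whose Wick square diverges.
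We work instead with the Riccati equation \eqref{Ric} and its lattice analogue, at each fixed time,
where the law of the chain is known by invariance.
We expand $V$ around the Toda potential, as in \cite{FFM,GMMP}.
The tail of this expansion changes the equation for the lattice Weyl function by $O(\eps^{1/4})$.
One singular product remains, between this function and the wave moving the other way.
Writing the Weyl function as a random walk plus a smoother remainder
reduces it to a Wick product, whose counterterm cancels by equipartition of energy.
The same decomposition gives the high energy estimate needed for uniqueness.

\begin{remark}
When $L=\infty$, the number $N$ may grow arbitrarily fast.
By a diagonal argument, Theorem \ref{THM:2} therefore also holds if one first takes
a limit in law as $N\to\infty$ at fixed temperature, and then lets $T\to0$.
Moreover, H\"older's inequality and invariance give uniform integrability, so all the correlation functions
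$\E\prod_{i=1}^k\jb{q^\eps(t_i),\varphi_i}$, $\varphi_i\in C_c^\infty(\R)$, converge.
The case $k=2$ is the low temperature limit of the sound peak.
\end{remark}

\begin{remark}
The proof uses compactness and gives no rate of convergence.
It does not cover potentials with $V'''(0)=0$,
for which the scaling and the expected limit are different.
\end{remark}

\section{Weyl functions of white noise}\label{SEC:2}

This section contains two estimates on Weyl functions.
The first is crude but holds up to the real axis.
The second is sharp along non-real rays.
We treat left Weyl functions; the right ones follow by the reflection $m(x)\mapsto-m(-x)$.

\subsection{Deterministic bounds}

We interpret $-\psi''+q\psi=z\psi$ as the linear system
\begin{equation}\label{sys}
\psi'=B\psi+\psi^{[1]},\qquad(\psi^{[1]})'=-B\psi'-z\psi
\end{equation}
for $(\psi,\psi^{[1]})$, whose coefficients are locally integrable. Its solutions satisfy
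\begin{equation}\label{flux}
\big(\Im(\bar\psi\psi^{[1]})\big)'=-(\Im z)|\psi|^2 .
\end{equation}
If $m$ is a left Weyl function, then $\psi=\exp\int_0^xm$ solves \eqref{sys} with $\psi^{[1]}=(m-B)\psi$.
By \eqref{flux} and the sign condition in \eqref{Ric},
\begin{equation}\label{L2}
|\Im z|\int_{-\infty}^x|\psi|^2dy\le|\psi(x)|^2\,|\Im m(x)| .
\end{equation}
In particular, the inequalities in \eqref{Ric} are strict, and $m_+-m_-$ never vanishes.

\begin{lemma}\label{LEM:crude}
Let $B$ be continuous and set $K(x)=1+\sup_{|y-x|\le1}|B(y)-B(x)|$.
Every Weyl function of $B'$ satisfies
\begin{equation}\label{crude}
|m(x)|\les\frac{(K(x)+|z|)^3}{|\Im z|}.
\end{equation}
If $K(x)\les\jb x^{1/3}$, there is at most one left and one right Weyl function at each $z$.
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $B(0)=0$.
Let $K_1=K(0)+|z|$, $\ell=(20K_1)^{-1}$ and $\Delta=\sup_{[-\ell,0]}|\psi'-m(0)|$.
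By \eqref{sys},
\[
\psi'(y)-m(0)=B(y)\psi(y)-\int_0^y(B\psi'+z\psi).
\]
Hence $\Delta\le2K_1+3K_1\ell(|m(0)|+\Delta)$, and so $\Delta\le3K_1+\frac15|m(0)|$.
If $|m(0)|\le100K_1$, then \eqref{crude} holds.
Otherwise, $|\psi(y)|\ge\frac13|y||m(0)|$ on $[-\ell,-\frac\ell2]$.
Then \eqref{L2} gives $|\Im z|\,\ell^3|m(0)|^2\les|m(0)|$, which is \eqref{crude}.

Let $m_1,m_2$ be two left Weyl functions. The Wronskian $\psi_1\psi_2(m_1-m_2)$ is constant.
If it is non-zero, then $|\psi_1\psi_2|\ges\jb x^{-1}$ by \eqref{crude}. This contradicts \eqref{L2}.
\end{proof}

Under $\mu_L$, the function $B$ is a Brownian motion on each interval of length $\min(1,L)$.
Thus $K(x)$ has Gaussian tails, and the growth condition in Lemma \ref{LEM:crude} holds almost surely.

\subsection{Stochastic estimate at high energy}

Write $z=-\kk^2$ with $\Re\kk>0$, and set
\begin{equation}\label{v}
v_\pm=m_\pm\pm\kk .
\end{equation}

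\begin{proposition}\label{PROP:ray}
Let $q$ have law $\mu_L$, and let $m_\pm$ be its Weyl functions.
Fix $\nu<\infty$. As $z\to\infty$ along a non-real ray from the origin, we have
\[
\sup_{x\in\R}\|v_\pm(x)\|_{L^\nu(\Omega)}\les|\kk|^{-\frac12}.
\]
\end{proposition}

\begin{proof}
We consider $m=m_-$ at $x=0$. On the ray, $\Re\kk\sim|\Im\kk|\sim|\kk|$.
Let $\ell=\min(1,L)$, and let
\[
\zeta(x)=\int_{-\ell}^xe^{-2\kk(x-y)}dB(y),\qquad-\ell\le x\le0,
\]
be the solution of the linearized equation. It is Gaussian, with
\[
\|\zeta(x)\|_{L^\nu}\les|\kk|^{-\frac12},\qquad
\|\zeta(x)-\zeta(y)\|_{L^\nu}\les|\kk|^{-\frac14}|x-y|^{\frac14}.
\]
By Kolmogorov's criterion, the event $\{\sup|\zeta|>1\}$ has probability $\les|\kk|^{-A}$ for every $A$.
Its contribution is negligible by \eqref{crude}. Hence we assume that $\sup|\zeta|\le1$.

For large $|\kk|$, the contraction principle gives a solution of
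\[
w(x)=-\int_{-\ell}^xe^{-2\kk(x-y)}(\zeta+w)^2(y)\,dy
\]
with $\sup|w|\les|\kk|^{-1}$.
Then $m^*=\kk+\zeta+w$ solves the Riccati equation on $[-\ell,0]$, and $m^*(-\ell)=\kk$.
It remains to estimate $d=m-m^*$.

Since $d'=-(2m^*+d)d$, either $d\equiv0$ or $d$ has no zero.
In the second case, $Y=\frac1d+\frac1{2\kk}$ satisfies
\[
Y'=2m^*Y+1-\frac{m^*}\kk,\qquad Y(-\ell)=\frac1{2\kk}\cdot\frac{m(-\ell)+\kk}{m(-\ell)-\kk}.
\]
The numbers $\Im m$ and $\Im\kk$ have the same sign.
Thus $|m+\kk|\ges|\kk|$, and therefore $|Y(-\ell)|\ges|\kk|^{-1}$.
Since $|m^*-\kk|\le2$, we obtain
\[
|Y(0)|\ge e^{c|\kk|}\big(|Y(-\ell)|-C|\kk|^{-2}\big)\ges|\kk|^{-1}e^{c|\kk|}.
\]
Hence $d(0)$ is exponentially small, and $|v_-(0)-\zeta(0)|\les|\kk|^{-1}$.
\end{proof}

\section{Uniqueness of Weyl solutions}\label{SEC:3}

Here we show that a Weyl solution is determined by its initial value,
and that the periodic flow of \cite{KT} produces Weyl solutions.

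\subsection{The Lax equation and transfer matrices}

Fix an even function $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$.
Given a Weyl solution, define continuous functions $\ld_\pm(t,x;z)$ by
\begin{equation}\label{ld}
\dx\ld_\pm=m_\pm,\qquad\jb{\ld_\pm(t),\chi}=\int_0^t\jb{J(m_\pm(s)),\chi}\,ds .
\end{equation}
By \eqref{mKdV}, the distribution $\dt\ld_\pm-J(m_\pm)$ does not depend on $x$. It vanishes by \eqref{ld}.
Set $\psi_\pm=e^{\ld_\pm}$.

For $z\in\C$, let $\Psi(t,x;z)$ be the row vector formed by the two solutions $\psi$ of \eqref{sys}, with $B=B(t)$,
for which $(\psi,\psi^{[1]})$ equals $(1,0)$ and $(0,1)$ at $x=0$.
It is continuous in $(t,z)$ and entire in $z$, with values in $W^{1,3}_\loc$.
For non-real $z$, we can write
\[
(\psi_+,\psi_-)(t,x;z)=\Psi(t,x;z)\,\mathbf C(t,z),\qquad\det\mathbf C=\psi_+\psi_-(m_--m_+)\ne0,
\]
with a continuous $2\times2$ matrix $\mathbf C$.

\begin{lemma}\label{LEM:entire}
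For each $t$, the matrix $\mathbf U(t,z)=\mathbf C(t,z)\mathbf C(0,z)^{-1}$ extends to an entire function of $z$.
\end{lemma}

\begin{proof}
We drop the subscript $\pm$ and first derive a linear equation for $\psi$.
For smooth $\ld$,
\[
e^\ld\ld'''=(e^\ld)'''-\tfrac32\big(e^\ld(\ld')^2\big)'+\tfrac12e^\ld(\ld')^3 .
\]
Mollify the equation $\dt\ld=J(m)$ in $x$, apply the chain rule and this identity, and remove the mollifier.
Since $\ld$ is continuous and $m\in C(\R;L^3_\loc)$, this gives
\[
\dt\psi=-\psi'''+\tfrac32(\psi m^2)'+\tfrac32\psi m^3+6z\psi' .
\]
Put $b=m-B$, so that $b'=-m^2-z$. Then $\psi m^2=\psi b^2+2B\psi'-B^2\psi$,
and $(\psi b^2)'=\psi mb^2-2\psi b(m^2+z)$. Substituting, we find
\begin{equation}\label{Lax}
\dt\psi=\mathcal P\psi:=-\psi'''+3\big(B\psi'-\tfrac12B^2\psi\big)'+\tfrac32B^2\psi'+3zB\psi+3z\psi' .
\end{equation}

Fix $z_0\in\C$ and $t_0\in\R$. The two entries of $\Psi(t_0,\cdot\,;z_0)$ are linearly independent.
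Hence there are test functions $\chi_1,\chi_2$ such that the matrix $\mathbf A(t,z)$ with rows $\jb{\Psi,\chi_i}$
is invertible near $(t_0,z_0)$.
Let $\mathbf D(t,z)$ be the matrix with rows $\jb{\mathcal P\Psi,\chi_i}$.
Both matrices are continuous in $(t,z)$ and entire in $z$. By \eqref{Lax},
\[
\dt(\mathbf A\mathbf C)=\mathbf D\mathbf A^{-1}(\mathbf A\mathbf C)
\]
near $(t_0,z_0)$, for non-real $z$.
The propagator of this linear ODE is holomorphic in a full neighborhood of $z_0$.
Thus $\mathbf C(s',z)\mathbf C(s,z)^{-1}$ extends holomorphically to that neighborhood for $s,s'$ near $t_0$.
Covering the interval between $0$ and $t$ by finitely many such time intervals,
we extend $\mathbf U(t,\cdot)$ to a neighborhood of $z_0$.
These local extensions agree off the real axis, and hence everywhere.
\end{proof}

\subsection{Proof of uniqueness}

\begin{proposition}\label{PROP:uniq}
Let $q_1,q_2$ be Weyl solutions on the same probability space, with $q_1(0)=q_2(0)$.
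Then $q_1=q_2$ almost surely.
\end{proposition}

\begin{proof}
After adding a constant to $B_2$, we have $B_1(0)=B_2(0)$.
By Lemma \ref{LEM:crude}, the two solutions have the same $m_\pm$, $\psi_\pm$ and $\mathbf C$ at time $0$.
Fix $(t,x)$ and set
\[
R(z)=\frac{(\psi_{1,+}\psi_{2,-}-\psi_{1,-}\psi_{2,+})(t,x;z)}{\det\mathbf C(0,z)},
\qquad u(z)=\log(1+|R(z)|^2).
\]
Then $R$ is the determinant of the matrix with rows $\Psi_i(t,x;z)\mathbf U_i(t,z)$, $i=1,2$.
By Lemma \ref{LEM:entire}, $R$ is entire. Hence $u$ is continuous and subharmonic on $\C$.

With the notation \eqref{v}, we have
$J(m_\pm)=\pm4\kk^3-v_\pm''\mp6\kk v_\pm^2+2v_\pm^3$.
Thus, by \eqref{ld}, the function $\wt\ld_\pm=\ld_\pm\pm(\kk x-4\kk^3t)$ satisfies
\begin{equation}\label{ld2}
|\wt\ld_\pm(t,x)|\les\int_{|y|\le|x|+1}|v_\pm(t,y)|\,dy
+\int_{|s|\le|t|}\int_{-1}^1\big(|v_\pm|+|\kk||v_\pm|^2+|v_\pm|^3\big)dy\,ds .
\end{equation}
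The exponents $\pm(\kk x-4\kk^3t)$ cancel in each product in $R$. Therefore
\begin{equation}\label{R}
|R|\le2e^X|G|,\qquad G=\frac1{(m_--m_+)(0,0;z)},
\end{equation}
where $X$ is the sum of the six quantities $|\wt\ld_{i,\pm}(t,x)|$ and $|\wt\ld_\pm(0,0)|$.
Since $|m_--m_+|\ge|\Im m_-|$, it follows from \eqref{L2} that
\begin{equation}\label{G}
\log^+|G|\le\log^+\frac1{|\Im z|}+2\int_{-1}^0|m_-(0,y;z)|\,dy .
\end{equation}

\step1{Growth in the plane}
Almost surely, $B_i(s)$ is continuous in $x$ for $s=0$, for $s=t$, and for almost every $s$.
Inserting \eqref{crude} in \eqref{ld2}--\eqref{G}, we obtain
\begin{equation}\label{u1}
u(z)\le\Lambda\jb z^9|\Im z|^{-3}\qquad\text{for all }z\notin\R .
\end{equation}
Here $\Lambda$ is a sum of integrals of $K^9$ over bounded sets.
By Definition \ref{DEF}\,(i), $\E\Lambda<\infty$.

To remove the singularity on the real axis, we use the classical inequality (see \cite{FS})
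\begin{equation}\label{FS}
u(z_0)^{\frac14}\les\int_{|z-z_0|<1}u^{\frac14}.
\end{equation}
For completeness, let $z_1$ maximize $(1-|z-z_0|)^8u(z)$ on this disc, and let $2\rho=1-|z_1-z_0|$.
Then $u\le2^8u(z_1)$ on the disc of radius $\rho$ about $z_1$.
The sub-mean value property gives $u(z_1)\les\rho^{-2}u(z_1)^{3/4}\int u^{1/4}$,
and \eqref{FS} follows since $u(z_0)\le(2\rho)^8u(z_1)$.

As $|\Im z|^{-3/4}$ is locally integrable, \eqref{u1} and \eqref{FS} yield $u(z)\les\Lambda\jb z^9$ on $\C$.
Hence $\E u$ is continuous and subharmonic, and $\E u(z)\les\jb z^9$.

\step2{Decay along rays}
Let $z\to\infty$ along a non-real ray.
By \eqref{ld2} and Proposition \ref{PROP:ray}, $X$ is bounded in $L^2(\Omega)$.
By the same proposition, $|G|\le|\kk|^{-1}$ outside an event of probability $\les|\kk|^{-A}$, for every $A$.
Together with \eqref{G}, this shows that $\log^+|G|$ is bounded in $L^2(\Omega)$.
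By \eqref{R}, $u(z)$ is bounded in $L^2(\Omega)$ and tends to $0$ in probability.
Thus $\E u(z)\to0$.

\step3{Conclusion}
Divide $\C$ by finitely many non-real rays into sectors of opening less than $\frac\pi9$.
By Steps 1 and 2 and the Phragm\'en--Lindel\"of principle, $\E u$ is bounded on $\C$.
A bounded subharmonic function on $\C$ is constant, and this constant is $0$ by Step 2.
Hence $R\equiv0$ almost surely.

By continuity, $\psi_{1,+}/\psi_{1,-}=\psi_{2,+}/\psi_{2,-}$ for all $(t,x)$, almost surely.
Taking the logarithmic derivative in $x$, we see that $d=m_+-m_-$ is the same for both solutions.
Since $d\ne0$ and $d'=-(m_++m_-)d$, so are $m_+$ and $m_-$.
Then $q_1=q_2$ by \eqref{Ric}.
\end{proof}

\subsection{The periodic flow}

\begin{lemma}\label{LEM:KT}
Let $L<\infty$ and let $q_0$ have law $\mu_L$.
The solution $q$ of \eqref{KdV} with $q(0)=q_0$ given by \cite{KT} is a Weyl solution.
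\end{lemma}

\begin{proof}
Property (i) in Definition \ref{DEF} follows from \cite{QV} and scaling.
Indeed, the mean $[q_0]$ is conserved and independent of $q_0-[q_0]$,
and it affects the mean-zero part of the solution only by a translation.

Let $B'$ be $L$-periodic and $z\notin\R$.
Translation by $L$ acts on the solutions $\psi$ of \eqref{sys} with determinant $1$.
By \eqref{flux}, it has no eigenvalue of modulus $1$.
Thus it has eigenfunctions $\psi_\pm$ that decay at $\pm\infty$.
Again by \eqref{flux}, they have no zeros, and $m_\pm=\psi_\pm'/\psi_\pm$ are periodic Weyl functions.
Since the eigenvalues are simple, $m_\pm-B=\psi_\pm^{[1]}/\psi_\pm$ depends continuously on $x$, $z$ and $B\in L^3_\loc$.

For a smooth periodic solution of \eqref{KdV}, the function $Y=\dt m_\pm-\dx J(m_\pm)$ is periodic,
and $(\psi_\pm^2Y)'=0$ by \eqref{Miura}. Hence $Y=0$.
Now approximate $q_0$ by smooth data in $H^{-2/3}$.
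The solutions converge in $C(\R;H^{-2/3})$.
Their primitives, normalized by $\int_0^LB=0$, converge in $C(\R;L^3_\loc)$ by Sobolev's inequality.
Then $m_\pm$ converge in the same space, and \eqref{mKdV} passes to the limit.
\end{proof}

\section{Weak universality: from FPUT to KdV}\label{SEC:4}

We now show that every limit point of the chain is a Weyl solution, up to a translation,
and we deduce Theorems \ref{THM:1} and \ref{THM:2}.

Throughout, $\eps\to0$ and $N\eps\to L$.
For a random variable $X$, we write $X=O(a)$ if, for each $\nu<\infty$, we have
$\|X\|_{L^\nu(\Omega)}\le C_\nu a$ for all $\eps\le\eps_\nu$.
The bound must be uniform in time, in the lattice site, and in $z$ in compact subsets of $\C\setminus\R$.
Constants may depend on $V$, on $L$, and on the length of the support of a test function.
By invariance, the variables $p_j,r_j$ within one period are independent at every fixed time.

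Set $h=\frac\eps2$, $\s_n=(-1)^n$, and
\[
\xi_{2j}=\frac{p_j}\eps,\qquad\xi_{2j+1}=-\frac{r_j}\eps,\qquad x_n=h(n-2\tau),\qquad\tau=3h^{-3}t .
\]
Then $q^\eps=\sum_n\xi_n\dl_{x_n}$. We also use the opposite wave, seen in the same frame, and its mean:
\[
\wt q^{\,\eps}=\sum_{n\in\Z}\s_n\xi_n\dl_{x_n},\qquad\g^\eps=\frac1{N\eps}\sum_{n=1}^{2N}\s_n\xi_n .
\]
Note that $\g^\eps$ is conserved.

By \eqref{V}, the region $|r_j|\ge1$ contributes at most $Ce^{-c/T}$ to any fixed moment of $e^{|r_j|}$ or $V'(r_j)$.
Hence $e^{|r_j|}=O(1)$, $p_j,r_j=O(\eps^{3/2})$, and Taylor's theorem gives
\begin{equation}\label{eta}
V'(r_j)-r_j=O(\eps^3),\qquad\eta_j:=V'(r_j)-(e^{r_j}-1)=O(\eps^{\frac92}).
\end{equation}
Integration by parts gives $\E V'(r_j)=0$ and $\E[r_jV'(r_j)]=T$. Thus
\begin{equation}\label{mom}
\xi_n=O(h^{\frac12}),\qquad\E\xi_n=O(h^2),\qquad\E\xi_n^2=h+O(h^2).
\end{equation}
If $h\le\dl\les1$ and the numbers $|a_n|\le1$ are deterministic,
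then the inequalities of Burkholder and Doob, applied within each period, give
\begin{equation}\label{walk}
\max_{0\le k\le\dl/h}\Big|\sum_{n=n_0}^{n_0+k}a_n\xi_n\Big|=O(\dl^{\frac12}).
\end{equation}

\subsection{Weyl functions on the lattice}

Let $z\in\C\setminus\R$ and $E=2-\eps^2z$. Consider the recursion
\begin{equation}\label{f}
f_j=E+p_j-g_{j-1},\qquad g_j=\frac{e^{r_j}}{f_j}.
\end{equation}
This is the transformation of Kac and van Moerbeke \cite{KvM} between the Toda and Volterra lattices.
We use it near the edge of the spectrum of the Toda Lax matrix,
which is related to $-\dx^2+q$ for smooth data in \cite{BKP}.

One step of \eqref{f} maps the half-plane $\{\Im f/\Im E>0\}$ into $\{\Im f/\Im E>1\}$.
Two steps map it into a compact subset of itself.
Hence \eqref{f} has a unique $N$-periodic solution in this half-plane. Set
\[
y_j=\frac{\Im f_j}{\Im E},\qquad\pi_j=\frac{g_j}{f_j},\qquad\Pi_{k,j}=\prod_{i=k}^{j-1}\pi_i\quad(k\le j).
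\]
The imaginary part of \eqref{f} reads $y_j=1+|\pi_{j-1}|y_{j-1}$. It follows that $|\Pi_{j-N,j}|<1$ and
\begin{equation}\label{tail}
\sum_{k\le j-\ell}|\Pi_{k,j}|=y_j\prod_{i=j-\ell+1}^j\Big(1-\frac1{y_i}\Big),\qquad\ell\ge0 .
\end{equation}
Since $\Pi_{j-N,j}$ is the derivative of the period map at its fixed point,
$f_j$ is smooth in $(p,r)$ and holomorphic in $z$.
With the principal branch of the logarithm, define
\begin{equation}\label{m}
m_{2j}=\eps^{-1}\log f_j,\qquad m_{2j+1}=-\eps^{-1}\log g_j=m_{2j}+\xi_{2j+1}.
\end{equation}
Then $\Im m_n/\Im z<0$.
Let $m^\eps(t,x;z)$ be the piecewise linear function of $x$ which equals $m_n$ at $x_n$.

\begin{lemma}\label{LEM:static}
We have $f_j-1=O(\eps)$, $m_n=O(1)$, $e^{\eps|m_n|}=O(1)$, and
\begin{equation}\label{dRic}
m_n-m_{n-1}=\xi_n-h(1+\s_n)(m_n^2+z)+O(h^{\frac32}).
\end{equation}
In particular, $m^\eps(t,x)-m^\eps(t,x')=O(|x-x'|^{1/2})$ for $|x-x'|\le1$.
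\end{lemma}

\begin{proof}
We adapt the proof of Lemma \ref{LEM:crude}, taking $j=0$.
Put $\alpha_i=e^{r_i}-1$ and $\beta_i=E-2+p_i$.
Let $K\ge1$ be the least number such that the sums of $r_i$, of $\alpha_i$ and of $\beta_i$
over all subintervals of $[-\eps^{-1},0]$ have modulus at most $\eps K$.
By \eqref{walk} and $\alpha_i-r_i=O(\eps^3)$, we have $K=O(1)$.
Let $\ell=\lfloor(10\eps K)^{-1}\rfloor$.
The event $\{\ell=0\}$ has probability $\les\eps^A$ for every $A$.
It is negligible, since $|f_0|\le|E|+|p_0|+e^{r_{-1}}/|\Im E|$. So we assume that $\ell\ge1$.

Define $u_0=1$, $u_{i+1}=f_iu_i$ and $d_i=u_{i+1}-u_i$. Then $d_0=f_0-1$, and \eqref{f} becomes
\[
d_i-d_{i-1}=\beta_iu_i-\alpha_{i-1}u_{i-1}.
\]
Let $\Delta=\max_{-\ell\le i\le0}|d_i-d_0|$. Summation by parts gives
$\Delta\le2\eps K\big(1+\ell(|d_0|+\Delta)\big)$, and so $\Delta\le\frac52\eps K+\frac14|d_0|$.
Suppose that $|d_0|\ge100\eps K$. Then $|u_{-k}|\ge\frac14k|d_0|$ for $\frac\ell2\le k\le\ell$.
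Moreover, $|\Pi_{-k,0}|=|u_{-k}|^2\exp(\sum_{i=-k}^{-1}r_i)\ge\frac12|u_{-k}|^2$. By \eqref{tail},
\[
\ell^3|d_0|^2\les y_0\le\frac{|d_0|}{\eps^2|\Im z|},
\]
and hence $|d_0|\les\eps K^3/|\Im z|$. This proves that $f_j-1=O(\eps)$.

The event $\{|f_j-1|>\frac12\}$ now has probability $\les\eps^A$ for every $A$, and $|f_j|\ge|\Im E|$ always.
Thus $f_j^{-1}=O(1)$, and the two bounds on $m_n$ follow.
For odd $n$, \eqref{dRic} is contained in \eqref{m}.
For even $n$, \eqref{f} says that
\[
e^{\eps m_n}+e^{-\eps m_{n-1}}=2-\eps^2z+\eps\xi_n .
\]
Expanding gives $m_n-m_{n-1}=\xi_n-\eps z-\frac\eps2(m_n^2+m_{n-1}^2)+O(\eps^2)$.
This is $O(h^{1/2})$, and \eqref{dRic} follows.
The last claim follows from \eqref{dRic} and \eqref{walk}.
\end{proof}

The next lemma shows that the difference between $V$ and the Toda potential is negligible.

\begin{lemma}\label{LEM:Volterra}
Let $F_n=\eps^{-1}\s_n(e^{\s_n\eps m_n}-1)$. Then
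\begin{equation}\label{Volterra}
\partial_\tau m_n=-(F_{n+1}-F_{n-1})+O(h^{\frac{13}4}).
\end{equation}
\end{lemma}

\begin{proof}
Set $D_j=\partial_\tau f_j-f_j(g_j-g_{j-1})$.
We have $e^{r_j}=f_jg_j$ and $p_j=f_j+g_{j-1}-E$. The first equation in \eqref{FPU} gives
\[
\frac{\partial_\tau g_j}{g_j}=f_{j+1}-f_j-\frac{D_j}{f_j}.
\]
Hence \eqref{Volterra} holds for $n=2j$ and $n=2j+1$ with the error $D_j/(\eps f_j)$,
and it suffices to show that $D_j=O(\eps^{17/4})$.

The second equation in \eqref{FPU} gives $D_j-\pi_{j-1}D_{j-1}=\eta_j-\eta_{j-1}$.
As $D_j$ is periodic,
\begin{equation}\label{D}
D_j=\eta_j+\sum_{k\le j}\Pi_{k,j}(\pi_{k-1}-1)\eta_{k-1}.
\end{equation}
By Lemma \ref{LEM:static} and \eqref{eta}, $y_i=O(\eps^{-1})$ and $(\pi_i-1)\eta_i=O(\eps^{11/2})$.
Let $\ell=\lceil\eps^{-1}\rceil$, and split the sum into the blocks $j-(a+1)\ell<k\le j-a\ell$, $a\ge0$.
Since all moments are controlled, the maximum of $|(\pi_{k-1}-1)\eta_{k-1}|$ over a block is $O(\eps^{21/4})$.

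For $a\ge1$, let $\bar y=O(\eps^{-1})$ be the average of $y_i$ over $j-a\ell<i\le j$.
By \eqref{tail} and the inequality between the harmonic and arithmetic means,
\[
\sum_{k\le j-a\ell}|\Pi_{k,j}|\le y_je^{-a\ell/\bar y}\le y_j\Big(\frac{\bar y}{a\ell}\Big)^2=O(\eps^{-1}a^{-2}).
\]
For $a=0$, the same sum equals $y_j$.
Summing over $a$ in \eqref{D}, we obtain $D_j=O(\eps^{17/4})$.
\end{proof}

For $\varphi\in C_c^\infty(\R)$, define
\[
M(t;\varphi)=h\sum_nm_n\varphi(x_n),\qquad
A(t;\varphi)=\sum_n\varphi(x_n)\,\s_n\xi_n\,\frac{m_n+m_{n-1}}2 .
\]
The second expression is the product of $m^\eps$ and $\wt q^{\,\eps}$.

\begin{lemma}\label{LEM:eq}
We have
\begin{equation}\label{eq}
\frac d{dt}M(t;\varphi)=h\sum_n\big(m_n\varphi'''(x_n)-(2m_n^3+6zm_n)\varphi'(x_n)\big)
+6A(t;\varphi')+O\big(h^{\frac14}\|\varphi\|_{C^4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{C^4}=1$. By \eqref{Volterra},
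\[
\frac{dM}{d\tau}=h\sum_n\Big(F_n\big(\varphi(x_n+h)-\varphi(x_n-h)\big)-2hm_n\varphi'(x_n)\Big)+O(h^{\frac{13}4}).
\]
Insert $F_n=m_n+h\s_nm_n^2+\frac23h^2m_n^3+O(h^3)$, expand $\varphi$, and multiply by $3h^{-3}$. This gives
\[
\frac{dM}{dt}=h\sum_n\big(m_n\varphi'''(x_n)+4m_n^3\varphi'(x_n)\big)+6\sum_n\s_nm_n^2\varphi'(x_n)+O(h^{\frac14}).
\]
In the last sum, we replace $\varphi'(x_n)$ by the average of $\varphi'(x_n\pm\frac h2)$, at the cost $O(h)$.
Shifting the index and using \eqref{dRic}, we obtain
\begin{align*}
\sum_n\s_nm_n^2\varphi'(x_n)
&=\frac12\sum_n\s_n\varphi'(x_n-\tfrac h2)(m_n^2-m_{n-1}^2)+O(h)\\
&=A(t;\varphi')-h\sum_n(1+\s_n)(m_n^3+zm_n)\varphi'(x_n)+O(h^{\frac12}).
\end{align*}
Since $m_n-m_{n-1}=O(h^{1/2})$, the alternating part of the last sum is $O(h^{1/2})$.
This proves \eqref{eq}.
\end{proof}

\subsection{Decoupling of the two waves}

The regularities of $m^\eps$ and $\wt q^{\,\eps}$ are $\frac12-$ and $-\frac12-$.
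Hence their product requires a stochastic estimate.
Fix a smooth partition of unity $1=\sum_{k\in\Z}\rho(\cdot-k)$, with $\rho\ge0$ supported in $(0,2)$.
Let $\dl_0=\frac1{10}\min(1,L)$.

\begin{proposition}\label{PROP:Wick}
Let $\varphi\in C_c^\infty(\R)$, $h^{1/2}\le\dl\le\dl_0$, and $\varphi_k=\varphi\,\rho(\dl^{-1}\cdot-k)$. Then
\begin{equation}\label{A}
A(t;\varphi)=\sum_km^\eps(t,k\dl)\,\jb{\wt q^{\,\eps}(t),\varphi_k}+O\big(\dl^{\frac12}\|\varphi\|_{C^1}\big).
\end{equation}
In particular, $A(t;\varphi)=O(\|\varphi\|_{C^1})$.
\end{proposition}

\begin{proof}
Let $\|\varphi\|_{C^1}=1$. By another partition of unity, we may assume that the support of $\varphi$
has length at most $\dl_0$. Then the variables $\xi_n$ that appear below are independent.

Let $a_k$ be the largest $n$ with $x_n\le k\dl$. For $n\ge a_k$, decompose
\begin{equation}\label{DPD}
m_n=m_{a_k}+S^k_n+w^k_n,\qquad S^k_n=\sum_{a_k<i\le n}\xi_i .
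\end{equation}
By \eqref{dRic}, the remainder satisfies $w^k_{a_k}=0$ and $w^k_n-w^k_{n-1}=O(h)$.
Inserting \eqref{DPD} in $A(t;\varphi_k)$ and summing over $k$, we get
\begin{align*}
A(t;\varphi)&=\sum_km_{a_k}\jb{\wt q^{\,\eps},\varphi_k}
+\sum_n\s_n\xi_n\sum_k\varphi_k(x_n)S^k_{n-1}\\
&\quad+\frac12\sum_n\s_n\varphi(x_n)\xi_n^2
+\sum_k\sum_n\s_n\xi_n\varphi_k(x_n)\frac{w^k_n+w^k_{n-1}}2
=:A_0+A_1+A_2+A_3 .
\end{align*}
There are $\les h^{-1}$ values of $n$ and $\les\dl^{-1}$ values of $k$, and at most two values of $k$ for each $n$.

By \eqref{walk} and Lemma \ref{LEM:static}, replacing $m_{a_k}$ by $m^\eps(t,k\dl)$ in $A_0$
costs $O(h^{1/2}\dl^{-1/2})=O(\dl^{1/2})$.

In $A_1$, centering all the $\xi_i$ costs $O(h^{1/2})$ by \eqref{mom}.
The result is a sum of martingale differences of size $O(h^{1/2}\dl^{1/2})$.
Hence $A_1=O(\dl^{1/2})$ by Burkholder's inequality.

In $A_2$, the Wick ordered squares $\xi_n^2-\E\xi_n^2$ are independent and centered, and they contribute $O(h^{1/2})$.
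By \eqref{mom}, the counterterm is $\frac h2\sum_n\s_n\varphi(x_n)+O(h)=O(h)$.

In $A_3$, we sum by parts in $n$. Each resulting term is the product of an increment of size $O(h)$
and a sum $\sum_{i\ge n}\s_i\xi_i\varphi_k(x_i)=O(\dl^{1/2})$.
Hence $A_3=O(\dl^{1/2})$ by H\"older's inequality.

This proves \eqref{A}. The last claim is the case $\dl=\dl_0$.
\end{proof}

In the frame of the right-moving wave, $m^\eps$ varies slowly in time, while $\wt q^{\,\eps}$ averages out.

\begin{lemma}\label{LEM:time}
\textup{(i)} For $|t-s|\le1$, we have $m^\eps(t,x)-m^\eps(s,x)=O(|t-s|^{1/20})$.

\noindent\textup{(ii)} For $\varphi\in C_c^\infty(\R)$ and $t_1<t_2$,
\[
\int_{t_1}^{t_2}\Big(\jb{\wt q^{\,\eps}(t),\varphi}-\g^\eps\int\varphi\,dx\Big)dt\longrightarrow0\qquad\text{in }L^2(\Omega).
\]
\end{lemma}

\begin{proof}
(i) By \eqref{Volterra} and Lemma \ref{LEM:static}, $\dt m^\eps=O(h^{-3})$. This suffices when $|t-s|\le h^5$.
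Otherwise, let $\dl=|t-s|^{1/10}\ge h^{1/2}$, and let $\varphi$ be a bump of integral $1$ and width $\dl$ centered at $x$.
By Lemma \ref{LEM:static}, $M(\cdot\,;\varphi)-m^\eps(\cdot,x)=O(\dl^{1/2}+h\dl^{-1})$.
By \eqref{eq} and Proposition \ref{PROP:Wick}, $M(t;\varphi)-M(s;\varphi)=O(\dl^{-5}|t-s|)$.
Both errors are $O(\dl^{1/2})$.

(ii) By \eqref{FPU} and \eqref{eta}, we have $\partial_\tau(\s_n\xi_n)=H_{n+1}-H_{n-1}$ with $H_n=\s_n\xi_n+O(h^2)$.
Thus, for $\phi\in C_c^\infty(\R)$,
\[
\frac{h^3}3\frac d{dt}\jb{\wt q^{\,\eps},\phi}=-4h\jb{\wt q^{\,\eps},\phi'}+O(h^2).
\]
It follows that $\int_{t_1}^{t_2}\jb{\wt q^{\,\eps},\phi'}dt=O(h)$, which proves the claim when $\int\varphi=0$.

Hence we may replace $\varphi$ by any $\omega\in C_c^\infty(\R)$ with $\int\omega=1$.
If $L<\infty$, choose $\omega$ with $\sum_k\omega(\cdot+kL)=L^{-1}$.
Then $\jb{\wt q^{\,\eps},\omega}-\g^\eps=\sum_{n=1}^{2N}a_n\xi_n$ with $\sup_{n,t}|a_n|\to0$, and \eqref{walk} applies.
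If $L=\infty$, then $\g^\eps\to0$ in $L^2(\Omega)$ and
$\limsup_{\eps\to0}\sup_t\|\jb{\wt q^{\,\eps}(t),\omega}\|_{L^2(\Omega)}\le\|\omega\|_{L^2}$ by \eqref{mom}.
The last norm can be made arbitrarily small.
\end{proof}

\subsection{Proof of Theorems \ref{THM:1} and \ref{THM:2}}

\step1{Tightness}
The function $m^\eps$ is holomorphic in $z$.
By Lemmas \ref{LEM:static} and \ref{LEM:time}\,(i), Cauchy's estimate and Kolmogorov's criterion,
$m_-^\eps:=m^\eps$ is tight in $C(\R^2\times(\C\setminus\R))$.

For fixed $z$, let $\mathcal E=q^\eps-\dx m^\eps-(m^\eps)^2-z$, and let $I$ be a bounded interval.
Summing \eqref{dRic}, we see that a primitive of $\mathcal E(t)$ is $O(h^{1/2})$ at each point of $I$.
Thus $\|\mathcal E(t)\|_{H^{-1}(I)}=O(h^{1/2})$.
The map $x\mapsto\dl_x$ is $\frac12$-H\"older continuous in $H^{-1}$, and the time derivatives of $x_n$, $\xi_n$ and $m_n$ are $O(h^{-3})$.
Hence we also have $\|\mathcal E(t)-\mathcal E(s)\|_{H^{-1}(I)}=O(h^{-C}|t-s|^{1/2})$ for some $C$.
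Interpolating these bounds and applying Kolmogorov's criterion, we find that
\begin{equation}\label{E}
\mathcal E\longrightarrow0\quad\text{in }C(\R;H^{-1}_\loc),\text{ in probability.}
\end{equation}
In particular, $q^\eps$ is tight in $\X$.

The map $\xi_n(\tau)\mapsto\xi_{-n}(-\tau)$ preserves \eqref{FPU}, \eqref{Gibbs} and $\g^\eps$,
and it sends $q^\eps(t,x)$ to $q^\eps(-t,-x)$.
Let $\check m^\eps$ be the function $m^\eps$ of the transformed chain, and set $m_+^\eps(t,x)=-\check m^\eps(-t,-x)$.
Then $m_+^\eps$ is tight, $\Im m_+^\eps/\Im z>0$, and \eqref{E} holds with $m_+^\eps$ in place of $m^\eps$.

\step2{The limiting equation}
Fix $\varphi\in C_c^\infty(\R)$ and $t_1<t_2$.
We claim that
\begin{equation}\label{avg}
\int_{t_1}^{t_2}\Big(A(t;\varphi)-\g^\eps\int m^\eps(t,x)\varphi(x)\,dx\Big)dt\longrightarrow0\qquad\text{in }L^1(\Omega).
\end{equation}
By \eqref{A} and Lemma \ref{LEM:static}, the integrand equals
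\[
\sum_km^\eps(t,k\dl)\Big(\jb{\wt q^{\,\eps}(t),\varphi_k}-\g^\eps\int\varphi_k\,dx\Big)+O(\dl^{\frac12}).
\]
Divide $[t_1,t_2]$ into intervals of length at most $\theta$, and freeze $m^\eps(t,k\dl)$ on each of them.
For fixed $\dl$, this costs $O(\theta^{1/20})$ by Lemma \ref{LEM:time}\,(i).
The frozen terms tend to $0$ in $L^1(\Omega)$ by Lemma \ref{LEM:time}\,(ii).
Letting $\eps\to0$, then $\theta\to0$, and then $\dl\to0$, we obtain \eqref{avg}.

Let $(q,m_+,m_-,\g)$ be a subsequential limit in law of $(q^\eps,m_+^\eps,m_-^\eps,\g^\eps)$.
By \eqref{E} and continuity in $z$, \eqref{Ric} holds for all $(t,z)$.
In particular, $q=\dx B$ for a real continuous function $B$ on $\R^2$.
By \eqref{eq} and \eqref{avg}, used for countably many $\varphi,t_1,t_2,z$, we have almost surely
\[
\dt m_\pm=\dx J(m_\pm)-6\g\,\dx m_\pm\qquad\text{for all }z\notin\R .
\]
The equation for $m_+$ follows from that for $m_-$ by the symmetry in Step 1.

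By invariance, \eqref{mom} and the central limit theorem, for each $t$ the distribution $q(t)$
has law $\mu_L$ and is independent of $\g$.
Hence
\[
q^\sharp(t,x)=q(t,x+6\g t)
\]
also has law $\mu_L$ at each time. It is a Weyl solution, with Weyl functions $m_\pm(t,x+6\g t)$.

\step3{Identification}
Step 2 shows that Weyl solutions exist for every $L\in(0,\infty]$.
Given two of them, we may realize them on one probability space, with the same initial value
and conditionally independent given that value.
By Proposition \ref{PROP:uniq}, they coincide.
Thus their conditional laws given $q(0)$ are the same Dirac mass.
This defines $\Phi^L$ and proves Theorem \ref{THM:1}\,(i). Part (ii) follows from Lemma \ref{LEM:KT}.

Next, apply Steps 1 and 2 to the chain and its reflection simultaneously.
For any limit point $(q,\hat q,\g)$, the central limit theorem shows that $(q(0),\hat q(0))$ has law $\mu_L\otimes\mu_L$
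and that $\g=-[\hat q(0)]$.
Since $q^\sharp=\Phi^L(q(0))$, we obtain the first formula in \eqref{limit}, and the second follows by symmetry.
All limit points therefore have the same law. This proves Theorem \ref{THM:2}.

Finally, let $L_k\to\infty$, and let $q_k$ be the first component of \eqref{limit} for $L=L_k$.
By Theorem \ref{THM:2}, there are $\eps_k\le\frac1k$ and $N_k$ with $|N_k\eps_k-L_k|\le1$
such that the laws of $q^{\eps_k}$ and $q_k$ are at Prokhorov distance at most $\frac1k$.
By the case $L=\infty$ of Theorem \ref{THM:2}, $q^{\eps_k}$ converges in law to $\Phi^\infty(q_0)$, and hence so does $q_k$.
The speed of the translation in \eqref{limit} is a centered Gaussian of variance $36/L_k\to0$,
and translations act continuously on $\X$.
This proves Theorem \ref{THM:1}\,(iii). \qed

\end{document}
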